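\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theom}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{expl}[theo]{Example}

\begin{document}

\title{Quantum Indices and Refined Invariants\\ of Real K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a toric surface, the Block--G\"ottsche polynomial is a signed count of real rational curves sorted by the area that they enclose. We prove a counterpart of this theorem of Mikhalkin for K3 surfaces, in classes of minimal degree. The signed number of real rational curves on a spherical component with a given quantum class is the Euler characteristic of a relative Hilbert scheme of points. Summing over the quantum index gives the refined invariant of G\"ottsche and Shende, that is, the Katz--Klemm--Vafa polynomial. We also define refined invariants in positive genus, which count M-curves whose ovals enclose prescribed areas, and we compute them by a product formula. The proofs use wall-crossing in place of tropical geometry.
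\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Enumeration of rational curves in K3 surfaces}

Let $Y$ be a complex K3 surface with a complete linear system of arithmetic genus $h$ whose members are all integral. The system contains finitely many rational curves. Counted with multiplicities, their number $e(h)$ is given by the Yau--Zaslow formula \cite{Bea,BL}:
$$Z(z)=\sum_{h\geqslant0}e(h)z^h=\prod_{m\geqslant1}(1-z^m)^{-24}.$$
This number has a refinement $N_h(q)\in\ZZ[q^{\pm1}]$ with $N_h(1)=e(h)$, defined by
$$\sum_{h\geqslant0}N_h(q)z^h=\prod_{m\geqslant1}\frac1{(1-z^m)^{20}(1-qz^m)^2(1-q^{-1}z^m)^2}.$$
It was introduced by S.~Katz, A.~Klemm and C.~Vafa \cite{KKV}. T.~Kawai and K.~Yoshioka \cite{KY} showed that it encodes the Euler characteristics of the relative Hilbert schemes $\cC_h^{[n]}$, which parametrize the curves of the system together with a subscheme of length $n$. It is also the refined count of rational curves of L.~G\"ottsche and V.~Shende \cite{GS1,GS2}, and so it is the K3 analogue of the Block--G\"ottsche polynomial \cite{BG}.

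Over the reals, V.~Kharlamov and R.~R\u asdeaconu \cite{KR} computed the number of real rational curves counted with Welschinger signs; see also \cite{Cr}. For some topological types this number is $N_h(-1)$, as observed in \cite{AB}.

For toric surfaces, real curves account for the whole polynomial. G.~Mikhalkin \cite{Mi} counts oriented real rational curves with $m$ prescribed points on the toric boundary, according to their quantum index. He proves that the result is
\begin{equation}\label{eq:mikhalkin}
(q^{1/2}-q^{-1/2})^{m-2}N(q),
\end{equation}
where $N(q)$ is a Block--G\"ottsche polynomial. T.~Blomme \cite{Blo} extended this to non-real boundary points, and I.~Itenberg and E.~Shustin \cite{IS1} extended the invariance to genus $1$ and $2$. Refined invariants thus have two geometric meanings, one through Hilbert schemes and one through real curves, and Blomme suggests in \cite{Blo} that these should be connected. In this paper we connect them for K3 surfaces.

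\subsection{Quantum indices of real curves}

Let $X$ be a real K3 surface. It has a real holomorphic $2$-form $\Omega$, which restricts to an area form on $\RR X$ and takes the place of the logarithmic area form of a toric surface. Let $L\subset\RR X$ be a spherical component, of area $a$.

Consider a real rational curve whose real circle is mapped to $L$, and choose one of its two halves. We can close the half by a membrane in $L$. There is a unique way of doing so with a membrane of area in $[0,a)$. We call the class $\gamma\in H_2(X,\ZZ)$ of the resulting cycle the \emph{quantum class} of the curve. Such cycles go back to Arnold and Rokhlin. Itenberg and Shustin \cite{IS2} use them to define a quantum index on del Pezzo surfaces.

Suppose that there is a conjugation invariant class $F$ with $F^2=0$ and $F\cdot L=1$. The pair $(L,F)$ plays the part of the positive quadrant and the compact torus in $(\CC^*)^2$. We can then write $\gamma\equiv b+kF$ modulo $L$, with $b$ orthogonal to $L$ and $F$. We call $b$ the \emph{degree} and $k\in\ZZ$ the \emph{quantum index} of the curve. The area of the membrane is
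$$\int_b\Omega+k\int_F\Omega\pmod a .$$
So the area is quantized, up to a shift that depends only on the degree.

\subsection{Refined enumerative geometry}

We count a nodal curve with the sign $(-1)^{\#\{\text{hyperbolic nodes}\}}$. This is the Welschinger sign, up to a factor that depends only on the genus and the linear system. We consider \emph{admissible} classes, which are those of minimal degree whose period is generic (Definition \ref{def:admissible}).

\begin{theom}[\ref{theo:hilbert}]
Let $\gamma$ be admissible, with $0<\int_\gamma\Omega<a$. Write $\gamma^2=2h-2$ and $(\gamma-L)^2=2n-2$. The signed number of oriented real rational curves with quantum class $\gamma$ is $\chi(\cC_h^{[n]})$.
\end{theom}

Let $R_b(q)$ be the signed count of curves of degree $b$, where a curve of quantum index $k$ has weight $q^k$.

\begin{theom}[\ref{theo:kkv}]
Let $b^2=2h-2\geqslant0$, and let all the classes $b+kF$ be admissible. If $|\int_b\Omega|<\int_F\Omega\leqslant a/h$, then
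$$R_b(q)=\frac{N_h(q)-N_h(1)}{(q^{1/2}-q^{-1/2})^2}.$$
\end{theom}

This is formula \eqref{eq:mikhalkin} for $m=0$, with its pole at $q=1$ removed. For every $h$ there are surfaces that satisfy the hypotheses and on which all the counted curves are nodal (Example \ref{ex:elliptic}).

Both results come from a formula that also holds in positive genus. Let $L_0,\dots,L_g$ be distinct spherical components. The M-curves of genus $g$ with one circle on each $L_i$ move in $g$-dimensional families, and we make them rigid by prescribing the areas of their membranes.

\begin{theom}[\ref{theo:main}]
Let $\gamma$ be admissible, with $\gamma^2=2h-2$ and $\gamma\cdot L_i=-l_i$. The signed number of these curves with quantum class $\gamma$ and generic prescribed areas is the coefficient of $z^hy_0^{l_0}\cdots y_g^{l_g}$ in
$$Z(z)\prod_{i=0}^g\left(\frac{y_i}{(1-y_i)^2}\prod_{m\geqslant1}\frac{(1-z^m)^4}{(1-y_iz^m)^2(1-y_i^{-1}z^m)^2}\right).$$
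In particular it depends neither on the areas nor on the surface.
\end{theom}

The closest earlier work is that of Y.-S.~Lin \cite{Lin}. He defines virtual counts of holomorphic discs with boundary on a special Lagrangian sphere in a K3 surface. Following K.~Fukaya \cite{Fu}, he shows that they jump when the boundary of a disc shrinks to a point, and he deduces that they are signed sums of closed Gromov--Witten invariants. The use of a rotation parameter below is taken from his work, and the case $g=0$ of our wall-crossing formula is his. We prove it again because we need its exact sign in terms of real nodes. What is new here is the identification of real curve counts with Hilbert schemes and with $N_h(q)$, and the invariants of positive genus. We do not treat classes of non-minimal degree, nor the refined counts of curves through points from \cite{GS2}.

Section \ref{sec:k3} constructs the deformations that we use, and Section \ref{sec:index} defines quantum classes and indices. The enumerative problems and the results are stated in Section \ref{sec:problems}. Section \ref{sec:wall} proves the wall-crossing formula up to a universal sign. In Section \ref{sec:proof} we find this sign on local models and then solve the global problem.

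\section{Real K3 surfaces and their deformations}\label{sec:k3}

\subsection{Real K3 surfaces}

We refer to \cite{Hu} for general facts on K3 surfaces. Let $X$ be a projective K3 surface with an antiholomorphic involution $\sigma$, and let $\RR X$ be its fixed locus. We identify $H=H_2(X,\ZZ)$ with $H^2(X,\ZZ)$. Choose a non-zero holomorphic $2$-form $\Omega$ with $\sigma^*\Omega=\overline\Omega$, and orient $\RR X$ by $\Omega$. Choose an ample class $\eta$ with $\sigma\eta=-\eta$.

We fix distinct components $L_0,\dots,L_g$ of $\RR X$ that are spheres, and put $a_i=\int_{L_i}\Omega>0$. Their classes are pairwise orthogonal, have square $-2$, and are orthogonal to $\eta$. When $g=0$ we write $L$ and $a$. Let
$$\Gamma=\Big\{\gamma\in H\ :\ \int_\gamma\Omega\in\RR\Big\}.$$

\begin{defi}\label{def:admissible}
A class $\gamma\in\Gamma$ is
\begin{itemize}
\item \emph{minimal} if $\eta\cdot\gamma$ is the smallest positive value of $\eta$ on $\Gamma$;
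\item \emph{generic} if $2\int_\gamma\Omega\notin\ZZ a_0+\dots+\ZZ a_g$;
\item \emph{admissible} if it is minimal and generic.
\end{itemize}
\end{defi}

These properties are preserved if we add multiples of the $L_i$ to $\gamma$, or forget some of the spheres.

\begin{rem}
A class $\gamma$ lies in $\Gamma$ exactly when $\gamma-\sigma\gamma$ is algebraic. Suppose that $\operatorname{Pic}X=\ZZ\eta$. If $\eta\in(1-\sigma)H$, the minimal classes are those with $\gamma-\sigma\gamma=\eta$. Otherwise they are those with $\gamma-\sigma\gamma=2\eta$.
\end{rem}

\subsection{Hyperk\"ahler rotation}

Let $\omega$ be the Ricci-flat K\"ahler form in the class $\eta$. By uniqueness, $\sigma^*\omega=-\omega$. Write $\Omega=\kappa+i\nu$, and rescale $\Omega$ by a positive constant so that $\kappa^2=\nu^2=\omega^2$ as forms. Both $\omega$ and $\nu$ vanish on $\RR X$.

\begin{lem}\label{lem:family}
There is a smooth family of closed forms $\kappa_s$, defined for $s$ in an open interval containing $[0,a_0/2)$, with the following properties.
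\begin{enumerate}
\item One has $\kappa_0=\kappa$ and $[\kappa_s]=c_s([\kappa]+sL_0)$ with $c_s>0$.
\item The form $\Omega_{s,\theta}=\kappa_s+i(\nu\cos\theta-\omega\sin\theta)$ is the holomorphic $2$-form of a complex structure $J_{s,\theta}$ for which $\sigma$ is antiholomorphic.
\item The form $\omega\cos\theta+\nu\sin\theta$ is a Ricci-flat K\"ahler form for $J_{s,\theta}$.
\end{enumerate}
\end{lem}

\begin{proof}
The metric is hyperk\"ahler. So there is a complex structure $K$ with holomorphic form $\nu+i\omega$ and K\"ahler form $\kappa$. For $K$, the involution $\sigma$ is holomorphic and $L_0$ is a smooth rational curve.

Let $0\leqslant s<a_0/2$. The $(1,1)$-class $[\kappa]+sL_0$ lies in the positive cone. It has degree $a_0-2s>0$ on $L_0$, and positive degree on every other irreducible curve. Hence it is a K\"ahler class, and this remains true for small negative $s$. Let $\kappa_s$ be its Ricci-flat representative, rescaled so that $\kappa_s^2=\omega^2$. It is $\sigma$-invariant and depends smoothly on $s$. Then $(\omega,\kappa_s,\nu)$ is a hyperk\"ahler triple, and rotating $(\nu,\omega)$ gives the structures $J_{s,\theta}$.
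\end{proof}

We write $X_s=(X,J_{s,0})$. These are real K3 surfaces with the same real part, the same ample class $\eta$ and the same group $\Gamma$. They therefore have the same minimal classes. The area of $L_0$ tends to zero as $s$ tends to $a_0/2$.

\section{Quantum indices of real curves}\label{sec:index}

\subsection{The quantum class of an oriented curve}

\begin{defi}
An \emph{oriented curve} on $(L_0,\dots,L_g)$ consists of:
\begin{itemize}
\item a smooth connected real curve $C$ of genus $g$, with $g+1$ real circles $O_0,\dots,O_g$;
\item a real map $f:C\to X$, birational onto its image, with $f(O_i)\subset L_i$;
\item the closure $S$ of one of the two components of $C\setminus\RR C$.
\end{itemize}
Oriented curves are considered up to isomorphism.
\end{defi}

The half $S$ is a sphere with $g+1$ holes, and we orient the circles $O_i$ as its boundary. A \emph{membrane} for $O_i$ is an integral $2$-chain $D_i$ in $L_i$ with $\partial D_i=-f(O_i)$. Up to homology, it is unique modulo $L_i$. A choice of membranes gives
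$$\gamma=\Big[f(S)+\sum_iD_i\Big]\in H,\qquad \cA_i=\int_{D_i}\Omega\in\RR.$$
The $L_i$ are linearly independent, so $\gamma$ determines the choice of membranes. The class of $f(C)$ is $\gamma-\sigma\gamma$.

\begin{prop}\label{prop:sum}
One has $\cA_0+\dots+\cA_g=\int_\gamma\Omega$. In particular $\gamma\in\Gamma$.
\end{prop}

\begin{proof}
The form $\Omega$ vanishes on the holomorphic curve $f(S)$.
\end{proof}

The \emph{quantum class} of the curve is the class $\gamma$ for which $0\leqslant\cA_i<a_i$ for all $i$.

\subsection{The quantum index of a rational curve}\label{sec:F}

Let $g=0$, and let $F\in H$ satisfy
$$\sigma F=F,\qquad F^2=0,\qquad F\cdot L=1,\qquad t:=\frac1a\int_F\Omega>0.$$
The lattice spanned by $F$ and $L$ is unimodular. If $\Lambda$ is its orthogonal complement, then $H/\ZZ L=\Lambda\oplus\ZZ F$.

\begin{defi}
An oriented rational curve has \emph{degree} $b\in\Lambda$ and \emph{quantum index} $k\in\ZZ$ if $\gamma\equiv b+kF$ modulo $L$.
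\end{defi}

Put $\tau=\int_b\Omega\big/\int_F\Omega$. By Proposition \ref{prop:sum}, every membrane has area $(k+\tau)ta$ modulo $a$. The shift $\tau$ is analogous to the shift by the arguments of the non-real boundary points in \cite{Blo}.

\subsection{Area of a small oval}

\begin{lem}\label{lem:oval}
Let $u$ be a holomorphic curve in $X$ that meets $L_i$ transversally at an interior point, with sign $\iota=\pm1$. Let $u_m$ be holomorphic curves in $X_{s_m}$, with $s_m\to0$, that converge to $u$ and have a boundary circle on $L_i$ that shrinks to this point. For large $m$, the map $u_m$ is an embedding near the point, and the small membrane of the circle has area of sign $-\iota$.
\end{lem}

\begin{proof}
By transversality, the branch of $u$ is transverse to its conjugate. So there are holomorphic coordinates $(v,w)$ with $\sigma(v,w)=(\overline w,\overline v)$ in which the branch is $\{w=0\}$. By Schwarz reflection, $u_m$ extends locally to a real annulus. These annuli converge to $\{vw=0\}$. By the Morse lemma, in real coordinates close to $(v,w)$ they are given by $vw=\varepsilon$. Since they contain a real circle, $\varepsilon>0$.

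The curve $u_m$ is the part $|v|\geqslant\sqrt\varepsilon$. Its small membrane is the disc $|v|\leqslant\sqrt\varepsilon$ in $L_i=\{w=\overline v\}$, oriented by the coordinate $v$. With this orientation, $\{w=\overline v\}$ meets $\{w=0\}$ with sign $-1$. Hence the orientation of the membrane is $-\iota$ times that of $L_i$.
\end{proof}

\section{Enumerative problems and refined curve counting}\label{sec:problems}

\subsection{Complex problem}

We put $e(h)=0$ for $h<0$, and $e(\gamma)=e(\frac12\gamma^2+1)$ for $\gamma\in H$. The scheme $\cC_h^{[n]}$ is empty if $h<0$ or $n<0$. Let
$$G(y,z)=\frac y{(1-y)^2}\prod_{m\geqslant1}\frac{(1-z^m)^4}{(1-yz^m)^2(1-y^{-1}z^m)^2},$$
expanded in the region $|z|<|y|<1$. We use the following two results.

\begin{theo}[Bryan--Leung \cite{BL}]\label{theo:BL}
For a primitive class $\gamma$, the genus zero Gromov--Witten invariant of the twistor family of a hyperk\"ahler K3 surface is $e(\gamma)$.
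\end{theo}

\begin{theo}[Kawai--Yoshioka \cite{KY}]\label{theo:KY}
One has
$$\sum_{h,n\geqslant0}\chi(\cC_h^{[n]})\,y^{n+1-h}z^h=Z(z)G(y,z)=\frac y{(1-y)^2}\sum_{h\geqslant0}N_h(y)z^h.$$
\end{theo}

The next expansion is classical. We include its short proof.

\begin{lem}\label{lem:G}
One has $G(y,z)=\sum_{l\in\ZZ}\sum_{j\geqslant0}(l+2j)\,y^lz^{j(j+l)}$. Equivalently,
\begin{equation}\label{eq:finite}
G(y,z)=\frac y{(1-y)^2}+\sum_{l\in\ZZ}\sum_{r\geqslant1}(|l|+2r)\,y^lz^{r(r+|l|)}.
\end{equation}
\end{lem}

\begin{proof}
Let $g_l$ and $g'_l$ be the Laurent coefficients of $G$ in the annuli $|z|<|y|<1$ and $1<|y|<|z|^{-1}$. The function $G-y/(1-y)^2$ is holomorphic at $y=1$, so $g_l-g'_l=l$. The product formula gives $G(zy,z)=zy^2G(y,z)$, so $g'_l=z^{l+1}g_{l+2}$. Iterating the relation $g_l=l+z^{l+1}g_{l+2}$ gives the first formula. The remainder $z^{j(j+l)}g_{l+2j}$ tends to zero, since Laurent coefficients grow at most exponentially. For $l<0$ the terms with $0\leqslant j\leqslant-l$ cancel under $j\mapsto-l-j$, and this gives \eqref{eq:finite}.
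\end{proof}

\subsection{Real problem}

Let $\gamma$ be minimal, and let $x=(x_0,\dots,x_g)\in\RR^{g+1}$ satisfy
\begin{equation}\label{eq:menelaus}
x_0+\dots+x_g=\int_\gamma\Omega.
\end{equation}
We say that $x$ is \emph{regular} if $x_i\notin\ZZ a_i$ for all $i$. Let $\cS(\gamma,x)$ be the set of oriented curves that have membranes with class $\gamma$ and areas $\cA_i=x_i$. For $g=0$, the class $\gamma$ determines $x$, and we may omit $x$.

An immersed circle in a sphere has sign $+1$ if it is regularly homotopic to an embedded circle, and $-1$ otherwise. The \emph{sign} $w(f)$ of an immersed oriented curve is the product of the signs of its circles. For a nodal curve, $w(f)=(-1)^{\#\{\text{hyperbolic nodes}\}}$.

For regular $x$ we define an integer $R(\gamma,x)$ in Section \ref{sec:perturbed}. By Lemmas \ref{lem:jacobian} and \ref{lem:immersed}, it has the following meaning.
\begin{itemize}
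\item If $g\geqslant1$, then for almost every $x$ the set $\cS(\gamma,x)$ is finite, its curves are immersed, and
$$R(\gamma,x)=\sum_{f\in\cS(\gamma,x)}w(f).$$
\item If $g=0$, the set $\cS(\gamma)$ is finite and $R(\gamma)$ is the sum of local multiplicities of its curves. The multiplicity of an immersed curve is $w(f)$.
\end{itemize}
In the setting of Section \ref{sec:F}, the refined count of degree $b$ is
$$R_b(q)=\sum_{k\in\ZZ}R(b+kF)\,q^k.$$

\subsection{Statement of the results}

\begin{theo}\label{theo:main}
Let $\gamma$ be admissible, with $\gamma^2=2h-2$ and $\gamma\cdot L_i=-l_i$. Let $x$ satisfy \eqref{eq:menelaus} and $0<x_i<a_i$. Then $R(\gamma,x)$ is the coefficient of $z^hy_0^{l_0}\cdots y_g^{l_g}$ in
$$Z(z)\,G(y_0,z)\cdots G(y_g,z).$$
\end{theo}

\begin{theo}\label{theo:hilbert}
Let $g=0$, and let $\gamma$ be admissible with $0<\int_\gamma\Omega<a$. If $\gamma^2=2h-2$ and $(\gamma-L)^2=2n-2$, then
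$$R(\gamma)=\chi(\cC_h^{[n]}).$$
\end{theo}

\begin{theo}\label{theo:kkv}
In the setting of Section \ref{sec:F}, let $b\in\Lambda$ be minimal, with $b^2=2h-2\geqslant0$. Assume that $|\tau|<1$ and $ht\leqslant1$. Whenever $b+kF$ is generic,
$$R(b+kF)=\chi\big(\cC_h^{[h-1-|k|]}\big).$$
If these classes are generic for all $k$, then
$$R_b(q)=\frac{N_h(q)-N_h(1)}{(q^{1/2}-q^{-1/2})^2}.$$
\end{theo}

For $h=1,2,3$, the polynomial $R_b(q)$ is
$$2,\qquad 3q+48+3q^{-1},\qquad 4q^2+72q+648+72q^{-1}+4q^{-2}.$$

\begin{expl}\label{ex:elliptic}
Let $Y$ be an elliptic K3 surface with fibre $F$ and section $L$, and let $\sigma$ be the fibrewise inversion. Assume that $\operatorname{Pic}Y$ is spanned either by $F$ and $L$, or by $F$, $L$ and the component $E$ of a fibre of type $I_2$ that misses $L$.

Let $\eta\in(\operatorname{Pic}Y)^\perp$ be primitive, of positive square. By the surjectivity of the period map, we can choose $Y$ with holomorphic form $\nu+i\omega$, where $[\omega]=\eta$ and $[\nu]$ is very general. Let $\kappa$ be a Ricci-flat K\"ahler form with $\kappa^2=\omega^2$, whose class is very general in $\operatorname{Pic}Y\otimes\RR$ and close to the ray of $F$. Then $\kappa+i\nu$ defines a real K3 surface $(X,\sigma)$ with $\operatorname{Pic}X=\ZZ\eta$, and $t$ is as small as we like.
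\begin{itemize}
\item In the first case, $\RR X$ consists of a sphere and a surface of genus $10$. The class $b=\eta$ is minimal, $\tau=0$, and the curves lie in $|2\eta|$. Theorem \ref{theo:kkv} applies to every $k\neq0$.
\item In the second case, $\RR X$ consists of a sphere and a surface of genus $9$. Take standard bases $(u,v)$ and $(u',v')$ of two orthogonal hyperbolic planes in $\Lambda$, with $E=u-v$. Put $b=u+u'+(h-1)v'$ and $\eta=2b-E$. Then $b$ is minimal, $b^2=2h-2$, and $0<\tau<\frac12$. All the classes $b+kF$ are generic. The curves lie in the primitive system $|\eta|$. These surfaces $X$ fill an open set of the real moduli space, which is Zariski dense in the complex one. So for general $X$ the curves are nodal, by Chen's theorem \cite{Ch}.
\end{itemize}
\end{expl}

\begin{coro}
In the second case of Example \ref{ex:elliptic}, a general $X$ with $ht\leqslant1$ contains at least $h\,e(h)/12$ real rational curves in $|\eta|$ whose real circle lies on the sphere.
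\end{coro}

\begin{proof}
Changing the half replaces $b$ by $b-E$, so no real curve is counted twice in $R_b$. By \eqref{eq:finite}, $R_b(1)$ is the coefficient of $z^h$ in $Z(z)\sum_{r,r'\geqslant1}(r+r')z^{rr'}=\frac1{12}zZ'(z)$.
\end{proof}

\begin{rem}
Changing the half replaces the quantum class $\gamma$ by $L-\sigma\gamma$, and so it exchanges $h$ and $n$ in Theorem \ref{theo:hilbert}. The symmetry $\chi(\cC_h^{[n]})=\chi(\cC_n^{[h]})$ is thus the reversal of the complex orientation.
\end{rem}

\section{Moduli spaces and wall-crossing}\label{sec:wall}

In this section $\gamma$ is minimal and $|\theta|$ is small, so that $\omega$ tames $J_{s,\theta}$. The parameter $s$ stays in a compact interval, and areas on the spheres are measured with $\kappa_s$. A \emph{bordered curve} is a map $u:S\to X$ from a sphere with $g+1$ holes, whose $i$-th boundary circle is sent to $L_i$, and which has membranes with class $\gamma$. The complex structure of $S$ is free to vary.

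\subsection{Degenerations}

\begin{lem}\label{lem:compact}
Consider a Gromov limit of bordered curves that are holomorphic for almost complex structures converging to $J_{s,\theta}$. Then $\theta=0$, and the limit has exactly one non-constant component. This component is injective outside a finite set, and its domain is obtained from $S$ by shrinking some boundary circles to points. If no circle shrinks, the limit is the half of an oriented curve in $X_s$.
\end{lem}

\begin{proof}
The form $\im\Omega_{s,\theta}$ vanishes on the limit and on the $L_i$. Its integral on $\gamma$ is $-(\eta\cdot\gamma)\sin\theta$, so $\theta=0$. Each non-constant component, closed by membranes, then gives a class in $\Gamma$ on which $\eta$ is positive. By minimality there is only one such component.

The domain of the limit is obtained by collapsing arcs and circles in $S$. An arc between two different boundary circles cannot collapse, since the $L_i$ are disjoint. Every other arc or circle separates $S$, and one of its two sides is mapped to a point. That side meets at most one boundary circle. By stability, it is a collar of this circle.

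If the component is closed, it is not a multiple cover, by minimality. Otherwise its double $C$ is an M-curve whose circles lie on distinct spheres. The normalization $C'$ of the image of $C$ has at least as many circles as $C$, and its genus is at most that of $C$. So $C'$ is an M-curve with one circle on each of the same spheres. A half of $C'$ has $\omega$-area at least $\eta\cdot\gamma$, by minimality. Hence $C\to C'$ has degree one.
\end{proof}

The same argument shows that closed curves in the class $\gamma$ cannot break or become multiple covers. Note also that $\gamma$ is primitive.

\subsection{The perturbed problem}\label{sec:perturbed}

We use the standard theory of somewhere injective holomorphic curves with Lagrangian boundary, for compact families of tame almost complex structures. See \cite{MS,Liu} for the first two points below, \cite[\S8.1]{FOOO} and \cite{CZ} for the third, and \cite{FOOO,Fu,Liu,ES} for the fourth.
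\begin{itemize}
\item[(C)] Curves of fixed topological type and bounded area satisfy Gromov compactness.
\item[(T)] After a small generic perturbation of the family, the somewhere injective curves form a manifold of the expected dimension. The evaluation at an interior point can be taken transverse to a given submanifold.
\item[(O)] A trivialization of the boundary condition orients the determinant line of a Cauchy--Riemann operator. This orientation is continuous in families and compatible with direct sums. In rank two, twisting the trivialization once along a boundary circle reverses it. Spin structures on the $L_i$ therefore orient the moduli spaces.
\item[(G)] In a one-dimensional moduli space, consider a regular curve with one boundary circle fewer, together with a transverse interior intersection point with the corresponding $L_i$. This pair is the end of exactly one arc of curves, along which that circle shrinks. Its boundary orientation is the product of the sign of the curve, the sign of the intersection, and a sign that depends only on the type of the domain and on the dimensions.
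\end{itemize}

The form $\Omega_{s,\theta}$ is real on the $L_i$, so the Maslov index vanishes. For a fixed almost complex structure, bordered curves then have expected dimension $g-1$. We let $\theta$ vary, and we impose the $g$ conditions
\begin{equation}\label{eq:areas}
\cA_i=x_i,\qquad 1\leqslant i\leqslant g.
\end{equation}
This gives a problem of expected dimension zero. By Lemma \ref{lem:compact} and Proposition \ref{prop:sum}, its solutions are the curves of $\cS(\gamma,x)$, with $\theta=0$.

Let $x$ be regular. A shrunken circle has membranes of area in $\ZZ a_i$, so no circle can shrink, and the set of solutions is compact. Perturb the family $\theta\mapsto J_{s,\theta}$ and the values $x_i$ slightly and generically. By (C), the new solutions are close to the old ones. In particular they are somewhere injective. By (T) and (O), they form a finite set of signed points. We define $R(\gamma,x)$ as its signed cardinality.

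The same argument applies to paths of data and gives compact oriented cobordisms. Hence $R(\gamma,x)$ does not depend on the perturbation, and it is locally constant in $(s,x)$ as long as $x$ is regular. It is unchanged if we add $L_i$ to $\gamma$ and $a_i$ to $x_i$.

For $g=0$ the set $\cS(\gamma)$ is finite, since a K3 surface is not uniruled. The \emph{local multiplicity} of a curve is the signed number of perturbed solutions close to it.

\subsection{The Jacobian at an immersed curve}

\begin{lem}\label{lem:jacobian}
An immersed curve $f\in\cS(\gamma,x)$ is a regular solution. Its sign is $w(f)$, up to a factor that depends only on $g$.
\end{lem}

We choose the orientation conventions so that this factor is $+1$.

\begin{proof}
Let $u=f|_S$, and write $\Omega_\theta=\Omega_{s,\theta}$. An immersed surface is a $J_{s,\theta}$-holomorphic curve exactly when $\Omega_\theta$ vanishes on it. Contraction with $\Omega_0$ identifies the normal bundle of $u$ with the canonical bundle of $S$. A normal field that is tangent to the $L_i$ along the boundary becomes a $(1,0)$-form $\alpha$ whose restriction to $\partial S$ is real. Since $\partial_\theta\Omega_\theta=-i\omega$ at $\theta=0$, the linearization of the problem is, up to fixed signs,
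$$(\vartheta,\alpha)\longmapsto\Big(d\alpha-i\vartheta\,u^*\omega,\ \int_{O_1}\alpha,\ \dots,\ \int_{O_g}\alpha\Big),\qquad\vartheta\in\RR.$$
This operator has index zero. Let $(\vartheta,\alpha)$ be in its kernel. By Stokes' formula, $\int_Sd\alpha$ is real. As $\int_Su^*\omega>0$, we get $\vartheta=0$. Then $\alpha$ is holomorphic and extends to $C$ by reflection. The circles $O_1,\dots,O_g$ are disjoint and independent in homology, and the periods of $\alpha$ on them vanish. Hence $\alpha=0$, and the operator is invertible.

The operator depends only on $S$ and on the positive area form $u^*\omega$. These data form a connected space. So its sign is constant if we orient the determinant line by trivializing $TL_i$ along $O_i$ with the frame (tangent, normal). By (O), passing to the spin orientation changes the sign once for each circle along which this frame is not compatible with the spin structure. On a sphere, compatibility distinguishes the two regular homotopy classes of immersed circles. This gives the factor $w(f)$.
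\end{proof}

\begin{rem}\label{rem:local}
The proof only uses a hyperk\"ahler neighbourhood of the curve, and surfaces $L_i$ with spin structures on which $\omega$ and $\nu$ vanish. In that generality, a circle has sign $+1$ if its frame has the same spin type as that of a small embedded circle.
\end{rem}

\begin{lem}\label{lem:immersed}
Let $g\geqslant1$. For almost every $x$ satisfying \eqref{eq:menelaus}, all the curves of $\cS(\gamma,x)$ are immersed.
\end{lem}

\begin{proof}
The non-immersed oriented curves form a countable union of real analytic manifolds. A tangent vector $\dot f$ to one of them gives a real holomorphic $1$-form $\alpha=\Omega(\dot f,df)$ on $C$. Up to sign, the derivative of $\cA_i$ is $\int_{O_i}\alpha$. The form $\alpha$ vanishes wherever $df$ does. The canonical system of $C$ has no base point, so these forms span a space of dimension less than $g$. We conclude by Sard's theorem.
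\end{proof}

It follows that $R(\gamma,x)$ does not depend on the numbering of the spheres.

\subsection{Wall-crossing theorem}

The walls are given by the conditions $x_i\in\ZZ a_i$. After renumbering the spheres and translating $\gamma$, it is enough to consider the wall $x_g=0$. We cross it along a short path of data, on which $x_g$ has a simple zero and $x_i\notin\ZZ a_i$ for $i<g$.
\begin{itemize}
\item If $g\geqslant1$, only $x_0$ and $x_g$ vary. We let $R'$ be the count $R(\gamma,(x_0,\dots,x_{g-1}))$ for the spheres $L_0,\dots,L_{g-1}$, taken on the wall.
\item If $g=0$, the parameter $s$ varies and $x_0=\kappa_s\cdot\gamma$. We let $R'=e(\gamma)$.
\end{itemize}
Let $R^\pm$ be the value of $R(\gamma,x)$ on the side $\pm x_g>0$.

\begin{theo}\label{theo:wall}
There is a sign $\varepsilon_g$, which depends only on $g$, such that
$$R^+-R^-=\varepsilon_g\,(\gamma\cdot L_g)\,R'.$$
\end{theo}

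\begin{proof}
Perturb the problem generically along the path. By Lemma \ref{lem:compact}, the only possible degeneration is the shrinking of the last circle, and its membrane is then trivial. By (G), the solutions form a compact oriented one-dimensional manifold. Its boundary consists of the solutions at the two ends of the path and of pairs $(u',p)$. Here $u'$ has one boundary circle fewer, and $p$ is an intersection point of $u'$ with $L_g$. If $u'$ has sign $m$ and $p$ has sign $\iota$, the pair contributes $\varepsilon_g m\iota$ to $R^+-R^-$.

The other membranes are disjoint from $L_g$. So for each $u'$ the signs $\iota$ add up to $\gamma\cdot L_g$. It remains to see that the signs $m$ add up to $R'$.

For $g\geqslant1$, the curves $u'$ are subject to the first $g-1$ conditions of \eqref{eq:areas}. They are the perturbed solutions that define $R'$.

For $g=0$, they are the spheres of class $\gamma$ in a perturbation of the two-parameter family $J_{s,\theta}$. The period
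$$\int_\gamma\Omega_{s,\theta}=\kappa_s\cdot\gamma-i(\eta\cdot\gamma)\sin\theta$$
has a non-degenerate zero at the point $(s_0,0)$ of the wall. We use it to orient the parameters. Consider the three-dimensional family formed by the twistor spheres of the triples $(\omega,\kappa_s,\nu)$. Near $J_{s_0,0}$, the class $\gamma$ has type $(1,1)$ along a smooth arc. Our family and the twistor sphere at $s_0$ are both transverse to this arc. So they contain small discs around $J_{s_0,0}$ that are homotopic through discs whose boundaries avoid the arc. Spheres of class $\gamma$ do not break near this point, and hence the two discs give the same count. No other point of the twistor sphere carries a curve of class $\gamma$. The count is therefore $e(\gamma)$, by Theorem \ref{theo:BL}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Local problems}

\begin{prop}\label{prop:sign}
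For every $g$, one has $\varepsilon_g=-1$.
\end{prop}

\begin{proof}
The sign in (G) is local and universal. We may therefore compute it at one regular pair $(u',p)$ of any unperturbed problem.

For $g=0$, take the quartic $z_0^4+z_1^4+z_2^4=z_3^4$, whose real part is a sphere $L$. Let $u'$ be the line $\{z_0=\zeta z_1,\ z_2=z_3\}$, where $\zeta^4=-1$. It meets $L$ transversally at the single point $p=(0:0:1:1)$. Its class $\gamma$ has $\kappa_s\cdot\gamma=\pm c_ss$. The line has normal bundle $\mathcal O(-2)$, and its period has a non-degenerate zero. So it is regular in the family $J_{s,\theta}$, and its sign is $m=e(0)=1$.

For $g\geqslant1$, take $\CC^2$ with its flat hyperk\"ahler structure, and let $L_g=\RR^2$. Let $u'$ be a domain in the line $\{z_2=iz_1\}$ that contains the origin $p$ and is bounded by $g$ round circles. These circles are real analytic. So they lie in disjoint annuli $L_0,\dots,L_{g-1}$ that are holomorphic for the rotated structure $K$, and on which $\omega$ and $\nu$ vanish. Choose spin structures on the annuli, and define the areas by a primitive of $\kappa$. By Remark \ref{rem:local}, the curve $u'$ is regular. Let $m$ be its sign.

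In both cases, consider the arc of curves given by (G). By Lemma \ref{lem:oval}, these curves are immersed, their new circle is small and embedded, and they lie on the side of the wall where $x_g$ has sign $-\iota$. By Lemma \ref{lem:jacobian}, they are regular and have sign $m$. The pair thus contributes $-m\iota$ to $R^+-R^-$.
\end{proof}

\subsection{Global problem}

For $j\in\ZZ^{g+1}$, write $\gamma_j=\gamma+\sum_ij_iL_i$. Define
$$\Phi(\gamma,x)=\sum_{\substack{j\in\ZZ^{g+1}\\ x_i+j_ia_i>0\ \text{for all }i}}e(\gamma_j)\prod_{i=0}^g(-\gamma_j\cdot L_i).$$
Only finitely many $j$ satisfy $\gamma_j^2\geqslant-2$, so the sum is finite.

\begin{prop}\label{prop:global}
If $\gamma$ is admissible and $x$ is regular, then $R(\gamma,x)=\Phi(\gamma,x)$.
\end{prop}

For $g=0$ we compare the two sides on a surface where the sphere is small.

\begin{lem}\label{lem:vanishing}
Let $g=0$ and let $\gamma$ be admissible on $X$. For $s$ close to $a/2$, both $R(\gamma)$ and $\Phi(\gamma)$ vanish on $X_s$.
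\end{lem}

\begin{proof}
The class $\gamma_j+\frac12(\gamma_j\cdot L)L$ is orthogonal to $L$ and does not depend on $j$. Pairing it with $\kappa_s/c_s$ gives
\begin{equation}\label{eq:rho}
\frac{\kappa_s\cdot\gamma_j}{c_s}+\frac12(\gamma_j\cdot L)(a-2s)=\rho,\qquad\text{where }\rho=\kappa\cdot\gamma+\frac12(\gamma\cdot L)a.
\end{equation}
Since $\gamma$ is generic, $\rho\neq0$.

For $s$ close to $a/2$, the finitely many $\gamma_j$ with $e(\gamma_j)\neq0$ have periods of the same sign as $\rho$. The sum $\Phi(\gamma)$ contains either none or all of them. The full sum vanishes, because the reflection in $L$ permutes the $\gamma_j$, preserves their squares, and changes the sign of $\gamma_j\cdot L$.

We now show that $\cS(\gamma)$ is empty. The class $3\eta$ embeds all the $X_s$ as real surfaces of fixed degree in a fixed projective space. The curves $f(C)$ also have fixed degree. By semialgebraic triviality and triangulation \cite[Chapter 9]{BCR}, the tuples $(X_s,\RR X_s,f(C),\operatorname{Sing}f(C))$ have triangulations of finitely many combinatorial types. In each of them, $f(S)$ and $L$ are simplicial chains with coefficients in $\{0,\pm1\}$, so there are finitely many possibilities for these chains. Choose a simplicial membrane for each possibility.

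We obtain a constant $M$, independent of $s$, with the following property. Every curve of $\cS(\gamma)$ has a membrane whose coefficients are at most $M$ in absolute value and whose class $\gamma_j$ satisfies $|\gamma_j\cdot L|\leqslant M$. The area of this membrane is $\kappa_s\cdot\gamma_j$, and the area of $L$ is $c_s(a-2s)$. So \eqref{eq:rho} gives $|\rho|\leqslant\frac32M(a-2s)$. This is false for $s$ close to $a/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:global}]
Like $R$, the function $\Phi$ is unchanged if we add $L_i$ to $\gamma$ and $a_i$ to $x_i$. When $x_g$ becomes positive, $\Phi$ gains the terms with $j_g=0$. For $g=0$ this is the single term $-(\gamma\cdot L)e(\gamma)$. For $g\geqslant1$ these terms add up to $-(\gamma\cdot L_g)\Phi(\gamma,(x_0,\dots,x_{g-1}))$. We argue by induction on $g$.

Let $g=0$, and move $s$ from $0$ to a value given by Lemma \ref{lem:vanishing}. Each function $\kappa_s\cdot\gamma_j/c_s$ is affine in $s$ and is non-zero at $s=0$. So the path crosses finitely many walls, and it crosses them transversally. By Theorem \ref{theo:wall} and Proposition \ref{prop:sign}, $R$ and $\Phi$ have the same jumps. They agree at the end of the path, and hence on $X$.

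Let $g\geqslant1$. We keep $X$ fixed and move $x$ in the affine space \eqref{eq:menelaus}. Walls with different indices $i$ are different hyperplanes of this space. For $g=1$, this is because $\gamma$ is generic. So any two regular points are joined by a path that crosses one wall at a time. By Theorem \ref{theo:wall}, Proposition \ref{prop:sign} and the induction hypothesis, $R-\Phi$ is constant. Finally, let $x_g$ be very negative. Then $\Phi$ has no non-zero term. Moreover $\cS(\gamma,x)$ is empty, because $\cA_g$ is continuous, hence bounded, on the compact space of stable bordered curves of class $\gamma$. The constant is therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
As $0<x_i<a_i$, the sum $\Phi$ runs over the $j$ with all $j_i\geqslant0$. We have
$$-\gamma_j\cdot L_i=l_i+2j_i,\qquad \tfrac12\gamma_j^2+1=h-\sum_ij_i(j_i+l_i).$$
Proposition \ref{prop:global} gives
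$$R(\gamma,x)=\sum_{j_0,\dots,j_g\geqslant0}e\Big(h-\sum_ij_i(j_i+l_i)\Big)\prod_i(l_i+2j_i).$$
By Lemma \ref{lem:G}, this is the required coefficient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:hilbert}]
With $l=-\gamma\cdot L$, we have $(\gamma-L)^2=2h+2l-4$. Hence $l=n+1-h$, and the result follows from Theorems \ref{theo:main} and \ref{theo:KY}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:kkv}]
The class $F$ lies in $\Gamma$ and is orthogonal to $\eta$. So $b+kF$ is minimal. If it is generic, Proposition \ref{prop:global} gives
$$R(b+kF)=\sum_{j>-(k+\tau)t}(2j-k)\,e\big(h-j(j-k)\big).$$

Consider first the indices $j$ between $0$ and $k$, ends included. If $k>0$, then $k+\tau>0$. They all occur, and their terms cancel under $j\mapsto k-j$. If $k<0$, then $k+\tau<0$, and none of them occurs. If $k=0$, the only such term is zero.

The other indices are $j=\max(0,k)+r$ and $j=\min(0,k)-r$, with $r\geqslant1$. For them, $j(j-k)=r(r+|k|)$. Their terms vanish unless $|k|\leqslant h-1$. In that case $|k+\tau|t<ht\leqslant1$, so the indices of the first kind occur and those of the second kind do not. For all $k$ we obtain
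$$R(b+kF)=\sum_{r\geqslant1}(|k|+2r)\,e\big(h-r(r+|k|)\big).$$

By \eqref{eq:finite}, this is the coefficient of $z^hy^{-|k|}$ in $Z(z)G(y,z)$. By Theorem \ref{theo:KY}, it equals $\chi(\cC_h^{[h-1-|k|]})$. Summing over $k$ and using \eqref{eq:finite} again, we find that $R_b(q)$ is the coefficient of $z^h$ in
$$Z(z)\Big(G(q,z)-\frac q{(1-q)^2}\Big)=\sum_{h\geqslant0}\frac{N_h(q)-N_h(1)}{(q^{1/2}-q^{-1/2})^2}\,z^h.$$
This finishes the proof.
\end{proof}

\end{document}
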